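\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\bR}{\mathbf R}
\newcommand{\h}{\mathfrak h}\newcommand{\bn}{\mathbf n}\newcommand{\bm}{\mathbf m}
\newcommand{\mm}{\mathfrak m}\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\begin{document}
\title{Desingularization of Einstein metrics at Kleinian points of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider an Einstein 4-orbifold of negative scalar curvature, and a Kleinian singular point at which the self-dual curvature operator has rank one. We prove that the singularity can be resolved by Einstein metrics, both locally and for nondegenerate asymptotically hyperbolic metrics. No condition on the derivatives of the curvature is required for $A_k$, $D_k$ ($k\geq5$), $E_6$, $E_7$ and $E_8$. For $D_4$ we need one more scalar condition.
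\end{abstract}
\maketitle

Noncollapsed Einstein 4-manifolds can degenerate to orbifolds, with Ricci-flat ALE spaces bubbling off at the singular points \cite{And89,BKN}. The basic bubbles are Kronheimer's gravitational instantons \cite{Kro}, which resolve the Kleinian singularities $\C^2/\Gamma$, $\Gamma\subset SU(2)$. We ask when this process can be reversed.

The answer involves the operator $\bR^+=W^++\frac{\mathrm{Scal}}{12}$ on self-dual 2-forms. Biquard \cite{Biq13} desingularized the $A_1$ points $p$ of an asymptotically hyperbolic (AH) Einstein orbifold under the condition $\det\bR^+(p)=0$. He assumed that the orbifold is nondegenerate, that is, without $L^2$ infinitesimal Einstein deformations. For closed orbifolds and Kähler bubbles, Ozuch \cite{Ozu22} proved that this curvature condition is necessary under Gromov--Hausdorff convergence.

Much less is known about existence for the other Kleinian singularities. Partial resolutions are constructed in \cite{Biq16}. The singularity $A_2$ is resolved in \cite{Biq18} when $\bR^+(p)$ has rank two and a second obstruction vanishes. For $A_k$, $D_k$ and $E_k$, that article expects $k$ obstructions, involving up to $2k-2$ derivatives of $\bR^+$.

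We treat the other way in which the determinant can vanish, where $\bR^+(p)$ has rank one. This is the form of the curvature of a Kähler--Einstein metric, but we impose it at the single point $p$. Let $M$ be the minimal resolution of the orbifold $M_0$ at $p$. By a \emph{desingularization} of $g_0$ we mean a sequence of Einstein metrics on $M$ converging to $g_0$ in the pointed Gromov--Hausdorff sense, and smoothly on compact sets away from $p$.

\begin{theo}\label{main}
Let $(M_0,g_0)$ be an oriented 4-orbifold with isolated singularities and $\Ric_{g_0}=-3g_0$. Let $p$ be a Kleinian singular point at which
\[\operatorname{rank}\bR^+_{g_0}(p)=1.\]
If $p$ has type $D_4$, assume also that for some unit vector $e\in\ker\bR^+(p)$, the quartic $x\mapsto\langle(\nabla^4_{x,x,x,x}W^+)e,e\rangle$ on $T_pM_0$ has no component of type $(2,2)$ for the complex structure $e$. Then:
\begin{enumerate}
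\item[(a)] every sufficiently small ball around $p$ has a desingularization;
\item[(b)] if $g_0$ is AH, with smooth conformal infinity, and nondegenerate, then it has a desingularization by AH Einstein metrics, whose conformal infinities converge to that of $g_0$.
\end{enumerate}
In (b), any set of such points can be resolved simultaneously, together with any $A_1$ points at which $\det\bR^+=0$.
\end{theo}

Thus at a point of rank one the derivatives of the curvature give no obstruction, however large $k$ is, except possibly for $D_4$. The statement is not a Kähler one: Lemma \ref{family}, applied to the complex hyperbolic metric, gives for every $\Gamma$ non-Kähler germs that satisfy the hypotheses. Rank one is also the case that is forced on a closed rigid orbifold with a single $A_1$ point \cite{Ozu21}. Our proof uses the negative sign of the Einstein constant. For a rigidity theorem in the positive closed case, see \cite{LO}.

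There are two limitations. The extra condition for $D_4$ has codimension one, and we do not know whether it can be removed. Also, as for the $A_2$ theorem of \cite{Biq18}, we do not exhibit a complete AH orbifold to which the new cases of (b) apply.

The idea is to move $g_0$ so that a second eigenvalue of $\bR^+(p)$ takes a small value $\lambda$, tied to the size of the bubble. Two effects then compete. One is proportional to $\lambda$ and comes from the quadratic terms of the Einstein equation, as in \cite{Biq16}. The other is proportional to $\lambda^{-1}$ and comes from the first nonzero derivative of $\bR^+$. For negative scalar curvature they can cancel. For $A_k$ they do so on the Gibbons--Hawking space with equally spaced collinear centres. For $D_k$ ($k\ge5$), $E_7$ and $E_8$, a first bubble leaves a point of type $A_{k-1}$, which is resolved in this way at a smaller scale.

In \S\ref{s1} and \S\ref{s2} we study harmonic functions on the instantons and the germ of $g_0$ at $p$. The finite-dimensional balancing problem is solved in \S\ref{s3}. In \S\S\ref{s4}--\ref{s5} we solve the Einstein equation modulo obstructions, following the scheme of \cite{Biq13}, with several scales as in \cite{Ozu22}. We do not expand the metric to high order. Instead, \S\S\ref{s6}--\ref{s7} compute the obstructions from the equations satisfied by the curvature of the solution. A degree argument in \S\ref{s8} makes them vanish.

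\section{Harmonic functions on gravitational instantons}\label{s1}

We write $\bR$ for $\bR^+$, and $\Delta=\nabla^*\nabla$. Let $B=\delta+\frac12d\tr$ be the Bianchi operator and $P=\frac12\nabla^*\nabla-\mathring R$. At an Einstein metric, the linearized Einstein operator is $P-\delta^*B$.

The group $\Gamma$ acts trivially on the spin representation $S_+$, hence on $\R^3=\Lambda^2_+\R^4$. Let $\h$ be the Euclidean space spanned by its root system, with roots of square length $2$. We use the following facts from \cite{Kro}.

The space $Y_\zeta$, for $\zeta\in\h\otimes\R^3$, is the hyperkähler quotient at level $\zeta$ of a flat space $\mathbb M$ of pairs of matrices by a compact group $G$. It is smooth when no root vanishes on $\zeta$. It is then diffeomorphic to the minimal resolution, and $H_2$ is the root lattice. For a closed 2-form $\Omega$, define $[\Omega]\in\h$ by $\int_\alpha\Omega=2\pi\alpha([\Omega])$. The $\R^3$-valued Kähler form $\omega$ has $[\omega]=\zeta$. In a chart at infinity, depending smoothly on $\zeta$, it differs from the flat form by $O(|\zeta|^2r^{-4})$. A null vector $\bn\in\C^3$ determines a complex structure, with holomorphic 2-form $\omega_\bn=\langle\bn,\omega\rangle$. For this structure, $Y_\zeta$ is the minimal resolution of the fibre over $\zeta_\bn=[\omega_\bn]$ of the semi-universal deformation of $\C^2/\Gamma$, pulled back to $\h_\C$.

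On $Y_\zeta$, the operator $2P$ is $\Delta$ on the trace and the Hodge Laplacian on $\mathrm{Sym}^2_0=\Lambda^2_-\otimes\R^3$ \cite{Biq16}. Its decaying solutions are the tensors $o(\Omega)$ corresponding to the $\R^3$-valued closed anti-self-dual $L^2$ forms $\Omega$. They are $O(r^{-4})$, satisfy $Bo(\Omega)=0$, and are parametrized by $[\Omega]\in\h\otimes\R^3$.

The case $A_1$ needs only \S\S\ref{s4}--\ref{s5} and the beginning of \S\ref{s6}, and we leave it aside until \S\ref{s8}. Let $n$ be the lowest degree of a nonconstant $\Gamma$-invariant polynomial $f$ on $\C^2$, and put $m=\frac n2+2$. Then
\[m=3,\ 4,\ 5,\ 6,\ 8\qquad\text{for}\qquad A_k,\ D_k,\ E_6,\ E_7,\ E_8 .\]
This is the degree of the second basic invariant of the Weyl group. The polynomial $f$ is unique up to scale, except for $D_4$, where there are two. In that case the objects $u,\phi,V$ below have two components, over which we sum.

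For a Weyl-invariant polynomial $q$ and a root $\alpha$, let $D_\alpha q$ be the polynomial $\alpha(\nabla q)/\alpha$. If $q$ has degree $j$ and $\phi$ is a symmetric $j$-tensor on $\R^3$, let $q^\phi(\zeta)$ be the polarization of $q$. It is linear in $\phi$ and equals $q(\zeta_\bn)$ when $\phi=\bn^{\otimes j}$.

\begin{lemm}\label{harm}
There is a real Weyl-invariant polynomial $u$ of degree $m$, not a multiple of $|\cdot|^m$, with the following property. To each trace-free symmetric $(m-2)$-tensor $\phi$ on $\R^3$ corresponds linearly a harmonic function $H_\phi$ on $Y_\zeta$, induced by an invariant polynomial of degree $n$ on $\mathbb M$, such that:
\begin{enumerate}
\item the $H_\phi$ and the constants are all the harmonic functions of growth $O(r^{n+1/2})$;
\item the mean of $H_\phi$ on a sphere of class $\alpha$, holomorphic for one of the complex structures, is $(D_\alpha u)^\phi(\zeta)$;
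\item if $V$ is trace-free of degree $m$ and $\omega=\sum\omega_j\otimes e_j$, then $\sum_jH_{V(e,e_j,\cdot)}\,\omega_j$ is closed, of class $(\nabla u)^{V(e,\cdot)}(\zeta)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Choose $f$ real for the real structure of $S_-^n$. A spinor of square $\bn$ gives holomorphic coordinates on $\mathbb M$, which form a pair of matrices. Take the normalized trace of the symmetrization of $f$ on this pair. We obtain a holomorphic function $f_\bn$ on $Y_\zeta$, polynomial of degree $m-2$ in $\bn$, and equal to $f$ when $\zeta=0$. Since there is no invariant of degree between $0$ and $n$, two such extensions of $f$ differ by a polynomial in $\zeta_\bn$. So we may assume that $f_\bn$ comes from the semi-universal deformation.

Put $H_\phi=f_\bn$ for $\phi=\bn^{\otimes(m-2)}$, and extend linearly. The invariant harmonic polynomials of degree $j$ on $\R^4$ form $S_+^j\otimes(S_-^j)^\Gamma$, which gives (1).

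The class $[f_\bn\omega_\bn]$ is a holomorphic, homogeneous and Weyl-equivariant function of $\zeta_\bn$, of degree $m-1$. Equivariant polynomial maps are generated by the gradients of the basic invariants, so this class is $\nabla u(\zeta_\bn)$ for an invariant $u$. If $u$ were a multiple of $|\cdot|^m$, then $(f-c)\omega_\bn$ would be exact on the Milnor fibre for some constant $c$. This is impossible: a monomial basis of the Milnor algebra of a quasi-homogeneous singularity gives a basis of the cohomology of the Milnor fibre \cite{Bri,Ste}, and $1$ and $f$ are independent in that algebra. The same argument shows that the two components of $u$ for $D_4$ are independent modulo $|\cdot|^4$.

Now (3) follows by linearity. So does (2), because on the sphere $\omega$ is a constant vector times the area form.
\end{proof}

Let $\zeta=\xi\otimes e_1$, with $|e_1|=1$ and $\xi$ in the open Weyl chamber. The Hopf action extends to $Y_\zeta$ and has weight $2$ on the holomorphic 2-form. Its moment map $\mm\sim r^2/2$ satisfies $\Delta\mm=-4$ \cite[\S2]{Biq16}. Let $\langle\cdot\rangle_\alpha$ be the mean on the exceptional curve of the simple root $\alpha$. Define $\bm(\xi)\in\h$, modulo $\xi$, by $\alpha(\bm)=\alpha(\xi)\langle\mm\rangle_\alpha$.

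On a curve of weight $j$, the function $\mm$ is an affine function of the area and increases by $j\alpha(\xi)$. In type $A_k$ the successive weights are $1-k,3-k,\dots,k-1$. Hence, in the usual coordinates,
\begin{equation}\label{mA}
\bm_i=\tfrac12\textstyle\sum_j|\xi_i-\xi_j|(\xi_i-\xi_j).
\end{equation}
In types $D$ and $E$ the central curve is fixed, and the weights along each leg are $2,4,\dots$ Let $v_1,v_2$ be the values of $\alpha(\xi)$ at the first two nodes of a leg. Then we may take
\begin{equation}\label{mD}
\alpha(\bm)=0,\quad v_1^2,\quad 2v_2(v_1+v_2)
\end{equation}
at the central node and at these two nodes respectively.

\section{The germ at the singular point}\label{s2}

The homogeneous solutions of degree $j$ of the flat equation $\delta W^+=0$ form $S_+^{j+4}\otimes S_-^j$. The invariant ones of lowest positive degree are therefore the matrices $H_{V(e_i,e_j,\cdot)}$ on $Y_0=\R^4/\Gamma$, with $V$ trace-free of degree $m$. For any metric, let $V$ be the corresponding component of $\frac1{n!}\nabla^nW^+(p)$.

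If the metric is Einstein and $\bR(p)$ has rank one, then in a radially parallel frame
\begin{equation}\label{jet}
\bR_{ij}=\bR_{ij}(p)+H_{V(e_i,e_j,\cdot)}+O(r^{n+1}).
\end{equation}
Indeed, suppose that $\bR-\bR(p)=O(r^j)$. The components of the curvature of $\Lambda^2_+$ that do not commute with $\bR(p)$ are then $O(r^j)$, so those of the connection form are $O(r^{j+1})$. Hence the leading term of $\bR-\bR(p)$ solves the flat equation, and \eqref{jet} follows. Averaging over the Hopf circles of $e$ shows that the extra hypothesis for $D_4$ means $V(e,e,e,e)=0$.

From now on, in case (a) of the theorem, $M_0$ denotes a small closed ball around $p$. In case (b), $x$ is a defining function of the conformal infinity.

\begin{lemm}\label{family}
In case (a), $h\mapsto(Ph,Bh|_{\partial M_0})$ has a bounded right inverse in Hölder spaces. In case (b), $P$ is an isomorphism between Hölder spaces with weight $x^{5/2}$. In both cases there is a smooth finite-dimensional family $g_\theta$ of Einstein metrics through $g_0$, AH in case (b), on which the values of $(W^+,V)$ at the points to be resolved are local coordinates.
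\end{lemm}
\begin{proof}
(a) After rescaling, the ball is close to the flat unit ball, so we may check the linear statements there. The boundary condition $Bh$ can be completed to an elliptic one, in the manner of \cite{And08}: add $\tr h$ and the trace-free tangential part of $h$. Indeed, for a decaying half-space solution of frequency $\xi$, with zero trace and tangential part $\varphi\cdot\mathrm{Id}$, the equation $Bh=0$ gives $2|\xi|\varphi=0$. So the range is closed and of finite codimension, with a smooth annihilator. It contains all polynomial data, since each $\partial_j$ is onto on harmonic polynomials. Hence the map is onto and has a right inverse.

Every polynomial solution of $\delta W^+=0$ is the linearized curvature of a polynomial tensor $h$ with $Ph=0$ and $Bh=0$. So the kernel maps onto the space of $(W^+,V)$. Now apply the implicit function theorem to $\Ric_g+3g+\delta_g^*B_{g_0}g=0$, with $B_{g_0}g=0$ on the boundary. The Bianchi identity gives $(\nabla^*\nabla-\Ric_g)B_{g_0}g=0$, so the solutions are Einstein.

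(b) The isomorphism, and the existence of an Einstein metric for every nearby conformal infinity, are in \cite{Biq00,Lee}. For the rest we use the duality argument of \cite{Biq13}; see also \cite{MV} and \cite[\S4]{Biq18}. Suppose that a linear form $T$ in the variations of $(W^+,V)$ vanishes on all these deformations and on the infinitesimal diffeomorphisms. It is a divergence-free distribution with finite support.

Write $\check T$ for its trace reversal, and solve $Pw=\check T$ with $w=O(x^3)$. Since $BP=B\delta^*B$, we get $Bw=0$. Green's formula against the deformations of the conformal infinity shows that the $x^3$ term of $w$ vanishes. An infinitesimal Einstein deformation that is $o(x^3)$ is trivial near infinity \cite[Théorème 2]{Biq08}. By analytic continuation along paths, $w=\delta^*X$ on the simply connected cover of a small punctured ball around each point.

Let $h$ be a local infinitesimal Einstein deformation, $\chi$ a cut-off function, and $f=(P-\delta^*B)(\chi h)$. Then $f$ is supported in an annulus and $Bf=0$. Hence $T(h)=(w,\check f)=(X,Bf)=0$. By (a), $T=0$.
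\end{proof}

By a diagonal argument, it suffices to prove the theorem after an arbitrarily small change of $V$, keeping $\bR(p)$ fixed.

\section{The model problem}\label{s3}

Let $\Pi=\ker\bR(p)$, and let $e_3$ be a unit normal to this plane. The restriction of $V$ to $\Pi$ is an arbitrary binary form of degree $m$. We shall choose a basis $(e_1,e_2)$ of $\Pi$ with $|e_1|=|\det(e_1,e_2)|=1$, not necessarily orthonormal, with dual basis $(e^1,e^2)$. We shall also choose a root subsystem, spanning $\h'\subset\h$, and three invariant polynomials $q_0,q_1,q_2$ on $\h'$. We write $p_j$ for the power sums.

\emph{Case I: $A_k$, $D_4$, $E_6$.} Choose $e_1$ with $V(e_1^m)=0$. This is possible because $m$ is odd, or by hypothesis for $D_4$. After a small change of $V$, we have $V(e_1^{m-1}e_2)\neq0$. Put
\[\h'=\h,\qquad q_0=V(e_1^m)\,u,\qquad q_1=V(e_1^{m-1}e_2)\,u,\qquad q_2=0 .\]

\emph{Case II: $D_k$ ($k\geq5$), $E_7$, $E_8$.} Removing the end of a shortest leg leaves a diagram $A_{k-1}$, which spans $\h'$. Write $\h=\R\varpi\oplus\h'$ and expand, for $x\in\h'$,
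\begin{equation}\label{taylor}
u(x_0\varpi+x)=b_0x_0^m+b_2x_0^{m-2}p_2+b_3x_0^{m-3}p_3+x_0^{m-4}(b_4p_4+b_4'p_2^2)+O(|x|^5).
\end{equation}
Put $\bar b=b_2-mb_0/(2|\varpi|^2)$. The numbers $\bar b,b_3,b_4$ do not change when a multiple of $|\cdot|^m$ is added to $u$. So, up to a common factor, we can compute them from $\sum x_i^4$ for $D_k$, and from $\sum_{\alpha>0}\alpha^m$ for $E_7$ and $E_8$.

The positive roots outside $\h'$ are $x_0+x_i+x_j+x_l$, together with $2x_0-x_i$ for $E_7$, and with $2x_0-x_i-x_j$ and $3x_0+x_i$ for $E_8$. The coefficient of $p_\ell$ is $k-2^{\ell-1}$ in $\sum(x_i+x_j)^\ell$, and $\frac12(k^2-(2^\ell+1)k)+3^{\ell-1}$ in $\sum(x_i+x_j+x_l)^\ell$. This gives:
\[\begin{array}{c|cccccc|c}
&|\varpi|^2&b_0&b_2&b_3&b_4&\bar b&4\bar bb_4/b_3^2\\\hline
D_k&k&k&6&4&1&4&1\\
E_7&7/2&483&390&-120&-60&-24&2/5\\
E_8&8&59712&31584&6720&5040&1728&27/35
\end{array}\]

\begin{lemm}\label{cusp}
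After a small change of $V$, there are a basis of $\Pi$ and a number $\epsilon_0\ne0$ such that the $a_j=\epsilon_0^{-1}V(e_1^je_2^{m-j})$ satisfy
\[2\bar ba_0=1,\qquad a_1=a_3=0,\qquad 2b_4a_4<9b_3^2a_2^2 .\]
\end{lemm}
\begin{proof}
We may assume that $V|_\Pi$ has simple roots and, changing its sign if necessary, that it takes positive values. Parametrize a component $\gamma$ of $\{V=1\}$ so that $\det(\gamma,\dot\gamma)=1$. Then $\ddot\gamma=-c\gamma$ for some function $c$. The functions $v_j=V(\dot\gamma^j\gamma^{m-j})$ satisfy $\dot v_j=(m-j)v_{j+1}-jcv_{j-1}$. Hence $v_1=0$, $c=(m-1)v_2$, and
\[\dot v_2=(m-2)v_3,\qquad\dot v_3=(m-3)v_4-3(m-1)v_2^2 .\]

The function $v_2$ is a positive multiple of the Hessian determinant of $V|_\Pi$, which is negative along a simple root. So either $\gamma$ is closed, or $v_2\to-\infty$ at its ends. Thus $v_2$ has a maximum, at which $v_3=0$ and $v_4\leq\frac{3(m-1)}{m-3}v_2^2$.

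The last column of the table lies in $\big(0,\frac{3(m-3)}{m-1}\big]$. Therefore $4\bar bb_4v_0v_4\leq9b_3^2v_2^2$, and we make the inequality strict by decreasing $v_4$ slightly. Take $e_1,e_2$ proportional to $\dot\gamma,\gamma$, and $\epsilon_0=2\bar bV(e_2^m)$.
\end{proof}

In Case II we put $q_0=b_3a_3p_3$, $q_1=b_3a_2p_3$ and $q_2=b_4a_4p_4$.

In both cases $q_0=0$ for the chosen $V$, and $q_0$ will vary with $\theta$. For $\xi$ in the open chamber of $\h'$, let $T_\xi$ be spanned by $\xi$ and by the gradient of $u$ (Case I) or of $p_3$ (Case II). These vectors are independent. Let $\pi_\xi$ be the projection onto $T_\xi^\perp$, and
\[\Psi(\xi)=\pi_\xi\Big(3\bm(\xi)+\nabla q_2-\tfrac12\nabla|\nabla q_1|^2\Big).\]

\begin{prop}\label{model}
There is a compact domain $\cD$ in a submanifold of the open chamber, of the same dimension as $T_\xi^\perp$, such that $\Psi$ does not vanish on $\partial\cD$ and has nonzero degree on $\cD$.
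\end{prop}
For $A_2$ we have $T_\xi^\perp=0$, and $\cD$ is any point.

\begin{proof}[Proof when $\h'$ has type $A$]
Modulo $p_2^2$ we have $|\nabla p_3|^2=9p_4$. So $\Psi=\pi_\xi(3\bm-c\nabla p_4)$ with $c>0$; in Case II this is Lemma \ref{cusp}. After scaling $\xi$, we may replace $\Psi$ by $\pi_\xi\mathcal G$, where $\mathcal G_i=2\bm_i-\frac23\xi_i^3-c'\xi_i$ and $c'$ is any constant.

Take for $\xi_0$ the points $-l,-l+1,\dots,l$, and let $c'=2l^2+2l+\frac13$. Summing squares in \eqref{mA} gives $\mathcal G(\xi_0)=0$. For $\eta\in\h'$, with partial sums $y_i$, we find
\[\langle d\mathcal G(\eta),\eta\rangle=-\tfrac13|\eta|^2-2\textstyle\sum_{i,j}|i-j|\eta_i\eta_j=-\tfrac13|\eta|^2+4\sum y_i^2\geq\tfrac23|\eta|^2 .\]
So $\xi_0$ is a nondegenerate zero on $\xi_0+T_{\xi_0}^\perp$.
\end{proof}

\begin{proof}[Proof for $D_4$]
Write $q_1=ap_4+b\Pf+cp_2^2$, with $\Pf=x_1x_2x_3x_4$ and $(a,b)\ne0$. Modulo polynomials in $p_2,p_4,\Pf$, we have $|\nabla q_1|^2=(16a^2+b^2/3)p_6$. At $\xi_0=(3,2,1,0)$, formula \eqref{mD} gives $\bm=(2,1,1,0)$. This is congruent to $\frac1{40}(3^5,2^5,1,0)$ modulo $T_{\xi_0}$. Thus $\Psi(r\xi_0)$ is a nonzero multiple of $r^2-c'r^5$ with $c'>0$, and it has a simple positive zero.
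\end{proof}

\begin{proof}[Proof for $E_6$]
Use coordinates $(x_0;x_1,\dots,x_6)$ with $\sum_1^6x_i=0$ and square norm $2x_0^2+p_2$. The simple roots are $x_i-x_{i+1}$ and $x_0-x_1-x_2-x_3$. The sum of the fifth powers of the 27 weights $\pm x_0-x_i$, $x_i+x_j$ shows that, up to a factor, $u=\frac1{30}(10x_0^2p_3+6p_5-5p_2p_3)$.

Split $\xi$ into its even and odd parts under the symmetry of the diagram:
\[\xi=(x_0;a,b,c,-c,-b,-a)+(0;\epsilon_1,\epsilon_2,\epsilon_3,\epsilon_3,\epsilon_2,\epsilon_1),\qquad\textstyle\sum\epsilon_i=0 .\]
In this proof only, put $X=x_0^2$, $N=X+a^2+b^2+c^2$, and
\begin{gather*}
\varphi=(Xa^2+b^2c^2,\ Xb^2+a^2c^2,\ Xc^2+a^2b^2),\\
P=\varphi_2-\varphi_3=(X-a^2)(b^2-c^2),\qquad Q=\varphi_1-\varphi_2=(X-c^2)(a^2-b^2).
\end{gather*}
Then $u=2\sum\varphi_i\epsilon_i+\frac23N\sum\epsilon_i^3+O(\epsilon^5)$. It follows that
\begin{equation}\label{fE}
f:=\tfrac34|\nabla u|^2=P^2+PQ+Q^2+9N\textstyle\sum\varphi_i\epsilon_i^2+N'\sum\epsilon_i^2+O(\epsilon^4),
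\end{equation}
with $N'$ independent of $\epsilon$. The equation $\Psi(r\xi)=0$ reads $\nabla f-\ell\,\bm\in T_\xi$, where $\ell$ is a positive constant times $r^{-5}$. We use $\ell>0$ as a variable in place of $r$.

Take $\epsilon=0$, $(b,c)=(4,3)$ and $x_0=a+7+v$. The vector $\nabla u$ is then odd, so the equation says that $\nabla f-\ell\,\bm$ is a multiple of $\xi$. The central root determines the multiple. By \eqref{mD}, the other roots give
\begin{equation}\label{even}
28d_1=\ell,\qquad a(a^2-9)d_2=\ell(2a^2-14a+25),\qquad(v+6)d_3=\ell v,
\end{equation}
where
\begin{gather*}
d_1=3(X-a^2)^2-P-2Q,\qquad d_2=3(X-16)^2+Q-P,\\
d_3=(2P+Q)(x_0+a)-(P+2Q)(a-4).
\end{gather*}

Let $F_1,F_2$ be the left minus the right side of the last two equations, after substituting $\ell=28d_1$. On the rectangle $8\le a\le10$, $0\le v\le2$, we have $P,Q,d_3>0$. On its sides:
\begin{align*}
a=8:&\quad F_1=-4(531X^2-133719X+3816960)<0&&(X\ge225),\\
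a=10:&\quad F_1=-70(63X^2-26103X+1085952)>0&&(289\le X\le361),\\
v=0:&\quad F_2=6d_3>0,\\
v=2:&\quad F_2=8\big(31Q-63(2a+9)(51a+214)\big)<0&&(Q\le29568).
\end{align*}
So $(F_1,F_2)$ has degree $\pm1$, and $\ell>0$ at its zeros by the last equation of \eqref{even}.

One odd equation remains. As fourth variable we use the displacement of $\xi$ along $\nabla u$. This changes the two roots $v_1,v_2$ of a long leg by $(P,Q)$, and those of the other long leg by $-(P,Q)$. In these coordinates, \eqref{mD} and \eqref{fE} show that the determinant of the variation of $\nabla f-\ell\,\bm$ with $\nabla u$ is
\[P\big[2\ell(a-4)(P+2Q)-9NQ(P+Q)\big].\]
We claim that it is negative at all the zeros found above. Since $Q=(X-9)(a^2-16)$, it suffices that $4\ell\le9N(X-9)(a+4)$. For $a\geq8$ we have $a(a^2-9)\le\frac9{10}(a+4)(2a^2-14a+25)$. So \eqref{even} gives
\[4\ell\le\tfrac{18}5(a+4)d_2\le\tfrac{18}5(a+4)(X-9)(3X+a^2-64).\]
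Finally $\frac25(3X+a^2-64)\le N$, because $X\le361<3a^2+253$. This proves the claim. The degree in the four variables is therefore $\pm1$ on a small neighbourhood of these zeros.
\end{proof}

\section{The bubbles and the weighted estimates}\label{s4}

For small $t>0$, put
\[s=t,\quad\lambda=t^{m-5/2}\quad\text{(Case I)},\qquad s=t^2,\quad\lambda=\epsilon_0t^{m-2}\quad\text{(Case II)},\]
and $\sigma=\sqrt s$. In both cases $|\lambda|\sqrt{t/s}\asymp t^{(n-1)/2}$. We shall glue in $Y_\zeta$, with metric $g_\zeta$, for
\begin{equation}\label{zeta}
\zeta=t\,\varpi\otimes(e_2+z_0e_3)+s\,(\xi\otimes e_1+\sigma\eta\otimes e_2+z\otimes e_3).
\end{equation}
The first term is absent in Case I. Here $\xi\in\cD$, while $\eta,z\in\h'$ and $z_0\in\R$ stay in fixed balls. All estimates are uniform in these parameters and in $\theta$, and $o(\cdot)$ refers to $t\to0$.

As $t\to0$, the rescalings of $Y_\zeta$ have the following limits:
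\begin{itemize}
\item at scale $\sqrt s$, the smooth instanton $Y'$ of the root system of $\h'$, with parameter $\xi\otimes e_1+z\otimes e_3$;
\item in Case II, at scale $\sqrt t$, the orbifold $Y_*$ with parameter $\varpi\otimes(e_2+z_0e_3)$, which has one singular point $p_*$, of type $A_{k-1}$;
\item flat cones at the other scales.
\end{itemize}

Only Case II needs comment; compare \cite{dBS,Taz}. Rescale by $t$, so that the level is $\zeta_*+\sigma\zeta'$, and let $x\in\mathbb M$ represent $p_*$. The quaternionic normal space $\mathbb M'$ to the orbit of $x$, with the action of the stabilizer, is Kronheimer's datum for $A_{k-1}$ \cite[\S3]{Kro}. Write the points of a slice as $x+y+y'$, with $y\in\mathbb M'$ and $y'\perp\mathbb M'$. The moment map equation determines $y'=O(|y|^2+\sigma)$. It then becomes $\mu'(y)=\sigma\zeta'+O(|y|^4+\sigma^2)$, where $\mu'$ is the moment map of $\mathbb M'$. Rescaling $y$ gives the stated smooth convergence.

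A simple root $\alpha$ of $\h'$ is indecomposable among the effective classes for the complex structure $\alpha(\zeta)/|\alpha(\zeta)|$. It is therefore represented by a holomorphic sphere $C_\alpha$, which converges at scale $\sqrt s$ to the corresponding sphere of $Y'$. We write $\langle w\rangle_\alpha$ for the mean of $w$ on $C_\alpha$, and $\bar w=\langle w\rangle_{\alpha_1}$ for one fixed simple root $\alpha_1$.

Let $r$ be a smooth function comparable to $\sqrt s+\operatorname{dist}(\cdot,C_{\alpha_1})$, and equal to the Euclidean radius for $r\geq C\sqrt t$. Put $\rho=r/\sqrt s$ and $r_t=\max(r,\sqrt t)$. Let $K=\{\rho\le C\}$ be a region containing all the $C_\alpha$. The notation $w=O(\mathfrak w)$ includes the bounds $|\nabla^jw|\le C_jr^{-j}\mathfrak w$. For our solutions these follow from elliptic estimates, on slightly smaller domains.

In Case II an invariant polynomial on $\mathbb M$ has no linear term in $y$. So
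\begin{equation}\label{Hin}
H_\phi-\bar H_\phi=O(t^{m-3}r^2)\qquad\text{for }r\le\sqrt t .
\end{equation}

\begin{lemm}\label{apriori}
Let $\mathcal L$ be one of the following operators on $Y_\zeta$, with a non-integer weight $\gamma$:
\begin{itemize}
\item $\Delta$ on functions, with $\gamma>0$, and $\gamma<4$ in Case II;
\item $\Delta$ on vector fields, with $0<\gamma<1$;
\item $P$, with $1<\gamma<2$.
\end{itemize}
Let $\sqrt s\ll r_1\le\infty$. Suppose that $r^{-\gamma}w$ is bounded, that $|\mathcal Lw|\le r^{\gamma-2}$ for $r\le r_1$, and that $|w|\le r^\gamma$ for $r_1/2\le r\le r_1$. Then $|w|\le Cr^\gamma$ for $r\le r_1$, under either of the following conditions:
\begin{itemize}
\item $|w|\le r^\gamma$ on $K$;
\item $w$ satisfies linear conditions on $K$ whose limits exclude all nonzero solutions of $\mathcal Lw=0$ of growth $O(\rho^\gamma)$ on $Y'$.
\end{itemize}
\end{lemm}
\begin{proof}
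Otherwise, normalize $w$ and rescale at points where $r^{-\gamma}|w|$ is nearly maximal. We obtain a nonzero solution of $\mathcal Lw=0$ on a limit space, with $|w|\le r^\gamma$. If the scale is comparable to $r_1$, this solution vanishes on an open set, which is impossible. The hypothesis on $K$ excludes $Y'$. The flat cones are excluded because $\gamma$ is not an integer.

There remains $Y_*$, where $w(p_*)=0$. A harmonic function of growth less than $4\le n$ is constant. A harmonic vector field of sublinear growth decays, and so it vanishes. For $P$, observe that $-1\in\Gamma$ and that $\Gamma$ fixes no vector of $\Lambda^2_-$. So $w$ is a multiple of the metric plus a tensor $o(\Omega_*\otimes e)$, where $\Omega_*$ spans the $L^2$ harmonic 2-forms. It suffices to see that $\Omega_*(p_*)\ne0$.

The anti-self-dual part of the derivative of the Killing field of the circle action is a multiple of $\Omega_*$ \cite[\S2]{Biq16}. If it vanished at $p_*$, the action near $p_*$ would be the Hopf action. A fixed curve of the chain $A_{k-1}$ would then be in position $k/2$. But the fixed curve is the central one, in position $2$ for $D_k$ with $k\ge5$, and in position $3$ for $E_7$ and $E_8$.
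\end{proof}

Fix $\varepsilon=10^{-3}$ and $\mu=2-\varepsilon$. For a harmonic $L^2$ form $\Omega$, let $[\Omega]'$ and $[\Omega]^0$ be the components of its class along $\h'$ and $\varpi$. Put
\[\kappa=s^{-1}|[\Omega]'|+t^{-1}|[\Omega]^0|,\qquad\tau=\kappa\,t^{0.99}.\]
The same argument by contradiction gives $\sup r^\varepsilon|\Omega|\le C\kappa t^{\varepsilon/2}$, because a decaying harmonic form with zero periods on $Y'$ or $Y_*$ vanishes. On the end, the maximum principle gives decay like $r^{-2}$. Hence
\begin{equation}\label{Om}
\Omega=O\big(\kappa\min((\sqrt t/r)^\varepsilon,\ t/r^2)\big).
\end{equation}

Fix a small $r_0$, and let $U=\{r\le r_0\}$.

\begin{lemm}\label{approx}
Let $\gamma\in\{\frac12,\frac32,\dots,n+\frac12\}$. Suppose that $w$ is a function on $U$, with $w=O(1)$ for $r\asymp r_0$ and $\Delta w=O(r_t^{\gamma-1}r^{-1})$. Then $w=c+H_\phi+O(r_t^\gamma)$, with $c$ and $\phi$ bounded, and $\phi=0$ if $\gamma<n$.
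\end{lemm}
\begin{proof}
Let $\chi$ be a cut-off function at $r\asymp r_0$. We solve $\Delta v=\Delta(\chi w)$ on $Y_\zeta$ with $v=O(r_t^\gamma)$. On the end $r\ge C\sqrt t$ this is a perturbation of the Euclidean problem, at a non-integer weight. After cutting off, there remains a source $O(t^{(\gamma-1)/2}r^{-1})$ supported in $r\le C\sqrt t$. Its potential is $O(t^{\gamma/2})$, by the uniform bound $C\operatorname{dist}^{-2}$ on the Green function \cite{LY}.

Now $\chi w-v$ is harmonic, of growth $\gamma$, and uniformly bounded for $r\asymp r_0$. Apply Lemma \ref{harm}(1).
\end{proof}

\section{The Einstein equation modulo obstructions}\label{s5}

Use the normal coordinates of $g_\theta$ at $p$ to glue $Y_\zeta$ to $M_0$. Let $\chi_t$ be a cut-off function equal to $1$ for $r\le t^{1/4}$ and to $0$ for $r\ge2t^{1/4}$. Put $\tilde g=\chi_tg_\zeta+(1-\chi_t)g_\theta$. Then $\tilde g-g_\zeta=O(r^2)$ on $U$.

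\begin{prop}\label{glue}
For small $t$ there are a metric $g$ on $M$ and a harmonic $L^2$ form $\Omega$ on $Y_\zeta$, depending continuously on $(\theta,\zeta)$, with the following properties.
\begin{enumerate}
\item $g\to g_\theta$ smoothly away from $p$ as $t\to0$. In case (b), $g$ is AH with the conformal infinity of $g_\theta$.
\item $\kappa=O(t^{-\varepsilon})$, and on $U$ we have
\[g-g_\zeta=O(r^\mu),\qquad\Ric_g+3g=o(\Omega)+O(\tau).\]
\item If $\Omega=0$, then $g$ is Einstein.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\chi$ be a fixed cut-off function equal to $1$ on $U$. We solve
\begin{equation}\label{mod}
\Ric_g+3g+\delta_g^*X=\chi\,o(\Omega),\qquad g=\tilde g+h,\quad X=B_{\tilde g}g+(1-\chi_t)\upsilon,
\end{equation}
with $X=0$ on the boundary in case (a). The unknowns are $h$, $\Omega$ and $\upsilon$. The last one lies in a fixed finite-dimensional space of compactly supported 1-forms on $M_0$.

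We measure $h$ in $C^{2,1/2}$ with weight $r^\mu$. We measure the equation, and $\Omega$, in $C^{1/2}$ with weight $r^{\mu-2}$. In case (b) we add the weight $x^{5/2}$ at infinity. The initial error is $O(1)$ on $r\le2t^{1/4}$ and zero elsewhere, so its norm is $O(t^{\varepsilon/4})$. The nonlinear terms satisfy uniform quadratic estimates, because $r^\mu$ is bounded and the geometry is bounded at scale $r$. It remains to find a uniformly bounded right inverse of the linearization.

\emph{On $Y_\zeta$.} The map $(h,\Omega)\mapsto Ph-o(\Omega)$ is onto, since at this weight the cokernel of $P$ is its $L^2$ kernel. Choose $h$ orthogonal in $L^2(K)$ to the kernel of $P$.

By Lemma \ref{apriori}, orthonormal bases of this kernel subconverge to orthonormal systems in the kernel on $Y'$. The limits span that kernel. In Case I this is because the dimension is constant. In Case II the kernel on $Y_\zeta$ contains $g_\zeta$ and the $o(\Omega)$, so it has dimension at least $3k+1$. The kernel on $Y'$ has dimension at most $3(k-1)+4$, since $\mathbb Z_k$ leaves invariant four constant symmetric tensors and no linear ones.

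So Lemma \ref{apriori} bounds $h$ in terms of the data and $\Omega$. If $\Omega$ were not bounded by the data, rescaling would give $Ph=o(\Omega)\ne0$ on $Y'$ or $Y_*$, with $h=O(r^\mu)$ and $\Omega\in L^2$. Integration by parts against $o(\Omega)$ rules this out.

\emph{On $M_0$.} Lemma \ref{family} solves $Ph=f$ for $f=O(r^{\mu-2})$, with $h$ equal to its 1-jet at $p$ plus $O(r^\mu)$. Any 1-jet is that of $\delta^*Z$, with $Z$ in a fixed finite-dimensional space of compactly supported vector fields. Then $h-\delta^*Z=O(r^\mu)$, and $P(h-\delta^*Z)+\delta^*\upsilon=f$ for $\upsilon=B\delta^*Z$. We have $\upsilon=O(r)$ by $\Gamma$-invariance, so truncating $\upsilon$ costs $O(t^{\varepsilon/4})$.

\emph{Patching.} Split the data with $\chi_t$ and solve the two problems. Cut off the inner solution logarithmically between $2t^{1/4}$ and $t^{1/8}$, and the outer one between $t^{3/8}$ and $t^{1/4}$. The error is $O(1/|\log t|)$ in operator norm. A Neumann series gives the right inverse, which is continuous in the parameters. The contraction principle now solves \eqref{mod}, with a solution of norm $O(t^{\varepsilon/4})$. This gives (1) and the bounds on $g-g_\zeta$ and $\kappa$.

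\emph{The gauge term.} The Bianchi identity and \eqref{Om} give
\[\tfrac12(\nabla^*\nabla-\Ric_g)X=B_g(\chi\,o(\Omega))=O(\kappa t^{\mu/2}r^{-1}).\]
The proof of Lemma \ref{apriori} applies to this operator with $\gamma=1-\varepsilon$. There is no kernel on $Y'$. There is one new limit space, $M_0$, on which $\nabla^*\nabla+3$ is injective. Near the boundary or the conformal infinity, $X$ is controlled by the maximum principle. Thus $X=O(\kappa t^{\mu/2}r^{1-\varepsilon})$ and $\delta^*X=O(\tau)$. In particular $X=0$ when $\Omega=0$.
\end{proof}

\section{The self-dual curvature}\label{s6}

On $U$, trivialize $\Lambda^2_+(g)$ by the orthonormal frame closest to $\omega$. We regard it as an $\R^3$-valued 2-form $\Sigma=\sum\Sigma_j\otimes e_j=\omega+O(r^\mu)$. Its connection form is $O(r^{\mu-1})$. We write $\bR_{ij}=\langle\bR e_i,e_j\rangle$ and $\Omega_i=\langle\Omega,e_i\rangle$.

The curvature of $\Lambda^2_+$, viewed as an $\R^3$-valued form, is $\bR\Sigma-E$, where $E$ is anti-self-dual and represents the trace-free Ricci tensor. We normalize $o(\cdot)$ accordingly, so that $E=\Omega+O(\tau)$. Also $\tr\bR=-3+O(\tau)$. Since $d\Omega=0$, the Bianchi identity and the Weitzenböck formula for $W^+$ \cite{Der} give
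\begin{align}
\nabla\bR\wedge\Sigma&=O(\tau r^{-1}),\label{bianchi}\\
\nabla^*\nabla\bR&=6\bR^2+18\bR+2(9-\tr\bR^2)+O(\tau r^{-2}).\label{weitz}
\end{align}

From now on $\Delta$ is the scalar Laplacian of $g_\zeta$. As $\bR=O(r^{\mu-2})$, equation \eqref{weitz} gives
\begin{equation}\label{crude}
\Delta\bR_{ij}=O(r^{2\mu-4}+\tau r^{-2}).
\end{equation}
We know that $\tau\le t^{0.98}$. Lemma \ref{approx} then yields $\bR=\bar\bR+O(r_t^{1/2})$. Letting $t\to0$ at small fixed $r$, we see that $\bar\bR=\bR_{g_\theta}(p)+o(1)$.

The periods of $\Omega$ are measured on the $C_\alpha$ and, in Case II, on a fixed cycle in $Y_*\setminus p_*$ representing a multiple of $\varpi$. Let $Z$ be one of these cycles, at scale $\ell=\sqrt s$ or $\sqrt t$. The curvature is exact up to the square of the connection form. So
\begin{equation}\label{per0}
\int_Z\Omega=\int_Z\bR\omega+O\big(\ell^2(\ell^{2\mu-2}+\tau)\big).
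\end{equation}

We take $r_0$ and the range of $\theta$ small. Then $\bR$ has a simple eigenvalue $\lambda_3$ near $-3$ on $U$. As in \cite{Der,LeB}, we use its eigenform. Apply to $\Sigma$ the smallest rotation that makes $e_3$ this eigenvector. In the new frame $\bR=S\oplus\lambda_3$, with $S$ a symmetric form on $\Pi$.

We introduce one more parameter $y$, in a small interval, and two groups of equations. In the first, $\bar\bR_{i3}$ refers to the original frame.
\begin{gather}
\bar\bR_{13}=\bar\bR_{23}=0,\qquad\bar S=\lambda(e^2\otimes e^2+\sigma y\,e^1\otimes e^1),\tag{E0}\\
\Omega_3=0.\tag{E1}
\end{gather}
On (E0) we have $\bR_{g_\theta}(p)=\bR_{g_0}(p)+o(1)$. Then \eqref{per0} gives
\begin{equation}\label{A1}
s^{-1}[\Omega_3]'=-3z+o(1),\qquad t^{-1}[\Omega_3]^0=-3z_0\varpi+o(1).
\end{equation}

Assume (E0) and (E1) until the end of \S\ref{s7}, and put $\nu=1.9$. By \eqref{crude} and Lemma \ref{apriori}, $\bR-\bar\bR=O(r^\nu+\tau\rho^\nu)$. For $r\le C\sqrt t$, the last term is $O(\kappa t^{0.04})$. So \eqref{per0} gives $\kappa=O(|\lambda|+t^{\nu/2})$, and therefore $\tau=O(s^{\nu/2})$ in both cases. Using \eqref{per0} again, we conclude that
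\begin{equation}\label{first}
\bR-\bar\bR=O(r^\nu),\qquad z=O(s^{\nu/2}),\qquad z_0=o(1).
\end{equation}

We now work in the rotated frame, with indices $i,j\in\{1,2\}$. In this frame $\Sigma=\omega+O(r^\nu)$ and $E=\Omega+O(\kappa t^{0.9})$. The connection consists of $\beta=\nabla e_3$, with values in $\Pi$, and of a connection $\nabla^\Pi=d+\vartheta J$ on $\Pi$. Here $J$ is the rotation by a right angle, and $\beta,\vartheta=O(r^{\nu-1})$. For the appropriate sign of $J$, the curvature equations read
\begin{equation}\label{struct}
S\Sigma^\Pi-E^\Pi=Jd\beta-\vartheta\wedge\beta,\qquad d\vartheta=\lambda_3\Sigma_3-E_3+O(|\beta|^2).
\end{equation}

The $\Pi$-components of \eqref{bianchi} and \eqref{weitz} are
\begin{gather}
\nabla^\Pi S\wedge\Sigma^\Pi+(\lambda_3-S)\beta\wedge\Sigma_3=O(\tau r^{-1}),\label{beta}\\
(\nabla^\Pi)^*\nabla^\Pi S=18S-12\tr S+O(|S|^2+|\beta|^2+\tau r^{-2}).\label{eqS}
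\end{gather}
The first one shows that $\beta=O(|\nabla^\Pi S|+\tau r^{-1})$. So the second one is essentially linear in $S$:
\begin{equation}\label{lin}
S=O(\mathfrak w)\quad\Longrightarrow\quad\Delta S_{ij}=O(r^{\nu-2}\mathfrak w+\tau r^{-2}).
\end{equation}

\begin{prop}\label{outer}
We have $\kappa=O(|\lambda|t^{-0.1})$. Moreover
\[S_{ij}=\bar S_{ij}+H_{ij}-\bar H_{ij}+O(r_t^{n+1/2}),\]
where $H_{ij}=H_{\phi_{ij}}$ and $\phi_{ij}=V_\theta(e_i,e_j,\cdot)+o(1)$.
\end{prop}
\begin{proof}
Put $N=1+\tau\sqrt{t/s}\;t^{-n/2-1/4}$. Both $\tau r^{-2}$ and $|\lambda|r^{\nu-2}$ are $O(Nr_t^{n-1/2}r^{-1})$. Starting from $S=O(1)$, apply \eqref{lin} and Lemma \ref{approx} successively for $\gamma=\frac12,\frac32,\dots$ We get $S-\bar S=O(Nr_t^\gamma)$ as long as $\gamma<n$. At the last step we get the stated expansion, with $\phi_{ij}=O(N)$ and remainder $O(Nr_t^{n+1/2})$.

In particular $S=O(|\lambda|+Nt^{n/2})$ for $r\le C\sqrt t$. Integrate the first equation of \eqref{struct} over the cycles $Z$. Since $r^{\nu-2}\le Ct^{-0.1}$, we find
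\[\kappa\le Ct^{-0.1}(|\lambda|+Nt^{n/2})+o(\kappa).\]
But $Nt^{n/2}\le C|\lambda|+\kappa t^{0.24}$. Hence $\kappa=O(|\lambda|t^{-0.1})$, and $N=1+O(t^{0.14})$.

Finally, let $t\to0$ at fixed $r$ along a subsequence. The limit of $g_\theta$ has rank one at $p$, and comparison with \eqref{jet} identifies the limit of $\phi_{ij}$.
\end{proof}

\section{Asymptotics of the obstructions}\label{s7}

We begin with the larger bubble in Case II.

\begin{lemm}\label{level2}
In Case II,
\begin{equation}\label{A2}
\frac{[\Omega_1]^0}{\lambda t}=-2\bar ba_1\,\varpi+o(1),\qquad\frac{[\Omega_2]^0}{\lambda t}=(1-2\bar ba_0)\,\varpi+o(1),
\end{equation}
where the $a_j$ are computed for $g_\theta$.
\end{lemm}
\begin{proof}
Rescale by $t$ and pass to a limit on $Y_*\setminus p_*$. Let $\hat V=V_\theta/\epsilon_0$, and let $\hat H$ be the $3\times3$ matrix of functions attached to $\hat V$ by Lemma \ref{harm}(3). By Proposition \ref{outer}, Lemma \ref{harm}(2) and \eqref{taylor},
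\[S_{ij}/\lambda\longrightarrow\delta_{i2}\delta_{j2}+\hat H_{ij}-2b_2\hat V(e_i,e_j,e_2^{m-2}).\]
Comparing \eqref{beta} with Lemma \ref{harm}(3) shows that $\beta_i/\lambda\to-\frac13d\hat H_{i3}$.

Choose a compact domain in $Y_*\setminus p_*$ that contains $Z$ and has zero first Betti number. By \eqref{struct}, we can write there $\vartheta=d\psi+\vartheta'$, where $\psi\to0$ and $\vartheta'/t$ converges to a primitive of $-3\omega_3$. The first equation of \eqref{struct} becomes
\begin{equation}\label{gauge}
e^{\psi J}(S\Sigma^\Pi-E^\Pi)=Jd(e^{\psi J}\beta)-\vartheta'\wedge e^{\psi J}\beta .
\end{equation}
Integrate over $Z$. In the limit, $\Omega_i/(\lambda t)$ has the same period as $\sum_j\lim(S_{ij}/\lambda)\,\omega_j+\hat H_{i3}\omega_3$. By Lemma \ref{harm}(3), the product of this class with $\varpi$ is
\[|\varpi|^2\delta_{i2}+(mb_0-2b_2|\varpi|^2)\hat V(e_i,e_2^{m-1}).\qedhere\]
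\end{proof}

In Case II we assume from now on
\begin{equation}
[\Omega_1]^0=[\Omega_2]^0=0.\tag{E2}
\end{equation}
Thus in both cases $\kappa$ involves only the periods on the $C_\alpha$. Put $(d,r_1)=(n,r_0)$ in Case I, and $(d,r_1)=(2,\sqrt t)$ in Case II. Let $w=S-H$. We claim that
\begin{equation}\label{core}
\begin{aligned}
S-\lambda e^2\otimes e^2&=O\big((|\lambda|\sigma+\tau)\rho^d\big)&&\text{for }r\le r_1,\\
w-\bar w&=O(|\lambda|\sigma t^{1/5}+\tau)&&\text{on }K.
\end{aligned}
\end{equation}
In Case I this is Proposition \ref{outer}. In Case II, that proposition gives $w-\bar w=O(|\lambda|t^{1/4})$ for $r\le\sqrt t$. Then \eqref{lin} and Lemma \ref{apriori} improve this to $O((|\lambda|t^{1.2}+\tau)\rho^\nu)$. Together with \eqref{Hin}, this proves the claim.

\begin{lemm}\label{period}
For $i=1,2$ and each simple root $\alpha$ of $\h'$,
\[s^{-1}\alpha([\Omega_i])=\alpha(\xi)\langle S_{i1}\rangle_\alpha+\sigma\alpha(\eta)\langle S_{i2}\rangle_\alpha+o(|\lambda|\sigma^{3-i})+o(\kappa).\]
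\end{lemm}
\begin{proof}
On $C_\alpha$, the form $\omega$ is $\alpha(\zeta)/|\alpha(\zeta)|$ times the area form. By \eqref{first}, the restrictions to $C_\alpha$ satisfy $\Sigma_2=O(\sigma)$ and $\Sigma_3=O(s^{\nu/2})$. So by \eqref{struct}, $d\vartheta|_{C_\alpha}=O(s^{\nu-1})$. We can therefore write $\vartheta=d\psi+\vartheta'$ on $C_\alpha$, with $\psi=O(s^{\nu/2})$ and $\vartheta'=O(s^{\nu-1/2})$.

By \eqref{core}, we have on $C_\alpha$
\[S\Sigma^\Pi=O(|\lambda|\sigma+\tau),\qquad\beta=O\big(s^{-1/2}(|\lambda|\sigma+\tau)\big).\]
Integrate \eqref{gauge} over $C_\alpha$ and divide by $s$. The terms involving $\psi$ and $\vartheta'$ contribute $O(s^{0.9}|\lambda|\sigma)+o(\kappa)$. Replacing $\Sigma$ by $\omega$ costs $O(s^{\nu/2}\max_j|S_{ij}|)$. Here $S_{1j}=O(|\lambda|\sigma+\tau)$ and $S_{22}=O(|\lambda|+\tau)$. These errors are all of the stated size.
\end{proof}

The lemma and \eqref{core} show that $\kappa=O(|\lambda|\sigma)$, and so $\tau=o(|\lambda|\sigma)$.

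We compute the means of $H$ by Lemma \ref{harm}(2). We insert \eqref{zeta}, use $z=o(\sigma)$, and in Case II use \eqref{taylor}. With all polynomials evaluated at $\xi$, the result is
\begin{equation}\label{means}
\begin{aligned}
\langle H_{12}\rangle_\alpha/(\lambda\sigma)&=c_2+D_\alpha q_1+o(1),\\
\langle H_{11}\rangle_\alpha/(\lambda\sigma)&=c_1+D_\alpha\tilde q_0+\sigma\big(d(D_\alpha q_1)(\eta)+D_\alpha q_2\big)+o(\sigma).
\end{aligned}
\end{equation}
The constants $c_1,c_2$ may depend on $t$, but not on $\alpha$. The polynomial $\tilde q_0=q_0+o(1)$ is a multiple of $u$ in Case I, and of $p_3$ in Case II. Lemma \ref{period} now gives
\begin{equation}\label{A3}
\begin{aligned}
[\Omega_2]/(\lambda\sigma s)&=\eta+\nabla q_1-(D_{\alpha_1}q_1)\,\xi+o(1),\\
[\Omega_1]/(\lambda\sigma s)&=\nabla q_0+(y-D_{\alpha_1}q_0)\,\xi+o(1).
\end{aligned}
\end{equation}
The leading term of the second line lies in $T_\xi$. So our next equations are
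\begin{equation}
[\Omega_2]=0,\qquad(1-\pi_\xi)[\Omega_1]=0.\tag{E3}
\end{equation}

\begin{prop}\label{fine}
If (E0)--(E3) hold, then $[\Omega_1]=\lambda s^2(\Psi(\xi)+o(1))$.
\end{prop}
\begin{proof}
For $A_2$ there is nothing to prove. Otherwise, the harmonic functions on $Y'$ of growth less than $\gamma:=d+\nu$ are the constants and the functions of degree $d$ given by Lemma \ref{harm}.

These functions are limits of rescalings of functions $c+H_\phi$ on $Y_\zeta$. This is clear in Case I. In Case II, by \eqref{Hin}, the function $(f_\bn-\bar f_\bn)/(t^{m-2}\sigma)$ subconverges to a holomorphic function on $Y'$ of quadratic growth. Up to a constant, this is a multiple of the function $f'_\bn$ of $Y'$, normalized by $u'=p_3$. Comparing the means on the $C_\alpha$ by \eqref{taylor} shows that the multiple is $b_3\langle\bn,e_2\rangle^{m-3}$. So all three functions of degree $2$ on $Y'$ are obtained.

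Choose a space of functions $c+H_\phi$ that converges in this way to the full space on $Y'$. Transfer to $H_{11}$ the $L^2(K)$-projection of $w_{11}$ on this space. By \eqref{core}, this changes $\phi_{11}$ by $o(1)$, so \eqref{means} remains valid.

For $r\asymp r_1$, the new $w_{11}$ is $O(1)$ in Case I, and $O(|\lambda|t^{1/5}+\tau\rho^2)$ in Case II. There $|\lambda|s\rho^\gamma$ is of order $t^{-0.45}$ and $|\lambda|t^{0.05}$ respectively. Hence $w_{11}=O((|\lambda|s+\tau)\rho^\gamma)$ for $r\asymp r_1$.

Next, insert \eqref{core} in the $(1,1)$ entry of \eqref{eqS}. We have $\tr(e^2\otimes e^2)=1$ by our normalization of the basis. The connection acts on $\lambda e^2\otimes e^2$, in this entry, only through $\lambda|\vartheta|^2$. So
\begin{align*}
\Delta w_{11}&=-12\lambda+O\big(\lambda^2+|\lambda|r^{2\nu-2}+|\lambda|\sigma r^{\nu-2}\rho^d+\tau r^{-2}\big)\\
&=-12\lambda+o(|\lambda|)\rho^{\gamma-2}+O(\tau r^{-2}).
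\end{align*}
Lemma \ref{apriori} gives $w_{11}=O((|\lambda|s+\tau)\rho^\gamma)$.

Now use Lemma \ref{period} and \eqref{means}. The terms involving $\tilde q_0$ and the constants of $S_{11}$ lie exactly in $T_\xi$, and are killed by $\pi_\xi$. By (E3) it follows that $\kappa=O(|\lambda|s+\tau)$. Therefore $\kappa=O(|\lambda|s)$ and $\tau=o(|\lambda|s)$.

Consequently $w_{11}/(\lambda s)$ subconverges on $Y'=Y_{\xi\otimes e_1}$ to a solution of $\Delta w=-12$, of growth at most $\gamma$. The limit is $3\mm$ plus a harmonic function. By Lemma \ref{harm}(2), the harmonic function contributes an element of $T_\xi$.

Put $c=D_{\alpha_1}q_1$. Differentiating the definition of $D_\alpha$ gives
\[\alpha(\xi)\,d(D_\alpha q_1)(\eta)+\alpha(\eta)D_\alpha q_1=\alpha(\Hess q_1\cdot\eta).\]
So Lemma \ref{period} yields
\[[\Omega_1]/(\lambda s^2)=\pi_\xi\big(3\bm+\nabla q_2+\Hess q_1\cdot\eta-c\eta\big)+o(1).\]
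By \eqref{A3}, $\eta=-\nabla q_1+c\xi+o(1)$. Both $\eta$ and $\Hess q_1\cdot\xi$ lie in $T_\xi$ up to $o(1)$. Hence the last two terms reduce to $-\frac12\nabla|\nabla q_1|^2$. Finally, \eqref{A2} and \eqref{A3} show that $V_\theta$ tends to the value chosen in \S\ref{s3}.
\end{proof}

\section{Construction of the Einstein metrics}\label{s8}

Each of our estimates holds only where the preceding equations are satisfied. This is enough, by the following remark.

\begin{lemm}\label{degree}
Let $\cD_0,\dots,\cD_l$ be compact oriented domains. Let $\Psi_j:\cD_j\to\R^{\dim\cD_j}$ be nonzero on $\partial\cD_j$ and of nonzero degree. Let $\Phi_j$ be continuous maps on $\prod\cD_j$. Suppose that, for each $j$,
\[|\Phi_j-\Psi_j|<\min_{\partial\cD_j}|\Psi_j|\qquad\text{wherever }\Phi_0=\dots=\Phi_{j-1}=0 .\]
Then the $\Phi_j$ have a common zero.
\end{lemm}
\begin{proof}
Deform $\Phi_l$ linearly to $\Psi_l$, then $\Phi_{l-1}$ to $\Psi_{l-1}$, and so on. No common zero meets the boundary of the product. So the degree is the product of the degrees of the $\Psi_j$.
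\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first one point, not of type $A_1$. We pair equations and variables as follows, keeping the other components of $V_\theta$ fixed.
\[\begin{array}{l|l|l}
\text{equation}&\text{variables}&\text{estimate}\\\hline
\text{(E0)}&W^+_{g_\theta}(p)&\bar\bR=\bR_{g_\theta}(p)+o(1)\\
\text{(E1)}&z,\ z_0&\text{\eqref{A1}}\\
\text{(E2), in Case II}&a_0,\ a_1&\text{\eqref{A2}}\\
\text{(E3)}&\eta,\ \text{then }(y,q_0)&\text{\eqref{A3}}\\
\pi_\xi[\Omega_1]=0&\xi\in\cD&\text{Proposition \ref{fine}}
\end{array}\]
The variable $\eta$ ranges over a large ball, on which the first line of \eqref{A3} is $\eta$ plus a term bounded independently of the radius. The other variables in the first four rows range over small balls. For them, the limiting equations have a nondegenerate zero at the centre; for $(y,q_0)$ we first compose with an invertible linear map depending on $\xi$. The last row has nonzero degree by Proposition \ref{model}.

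By Lemma \ref{degree}, for every small $t$ there are parameters at which $\Omega=0$. By Proposition \ref{glue}, the corresponding metric is Einstein. The same estimates show that $g_\theta$ tends to the metric chosen in \S\ref{s3}. Since $g-g_\zeta=O(r^\mu)$ on $U$, the convergence also holds in the pointed Gromov--Hausdorff sense. The diagonal argument of \S\ref{s2} concludes.

At a point of type $A_1$, choose a unit vector $e_1\in\ker\bR(p)$ and take $\zeta=t\,\xi\otimes e_1$, with $\xi\neq0$ fixed. Then \eqref{per0} gives $[\Omega]/t=\xi\otimes\bR_{g_\theta}(p)e_1+o(1)$. The three components of $\bR_{g_\theta}(p)e_1$ serve as variables. This is the case treated in \cite{Biq13}.

Finally, for several points, take scales $t_{j+1}=t_j^{100}$, and list the equations one point after another. Proposition \ref{glue} holds with the same proof, the gauge term being bounded by the sum of the contributions of the points. When we estimate the equations at the $j$-th point, the forms $\Omega$ at the earlier points vanish. The later points add $O(t_j^{90})$ to $\tau$. This is negligible in all the estimates, since $|\lambda|s\geq ct_j^8$. So Lemma \ref{degree} applies again.
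\end{proof}

\begin{thebibliography}{Ozu22}
\bibitem[And89]{And89} M. T. Anderson, Ricci curvature bounds and Einstein metrics on compact manifolds, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem[And08]{And08} M. T. Anderson, On boundary value problems for Einstein metrics, \emph{Geom. Topol.} 12 (2008).
\bibitem[BKN89]{BKN} S. Bando, A. Kasue, H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, \emph{Invent. Math.} 97 (1989).
\bibitem[Biq00]{Biq00} O. Biquard, Métriques d'Einstein asymptotiquement symétriques, \emph{Astérisque} 265 (2000).
\bibitem[Biq08]{Biq08} O. Biquard, Continuation unique à partir de l'infini conforme pour les métriques d'Einstein, \emph{Math. Res. Lett.} 15 (2008).
\bibitem[Biq13]{Biq13} O. Biquard, Désingularisation de métriques d'Einstein. I, \emph{Invent. Math.} 192 (2013).
\bibitem[Biq16]{Biq16} O. Biquard, Désingularisation de métriques d'Einstein. II, \emph{Invent. Math.} 204 (2016); section numbers as in arXiv:1311.0956.
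\bibitem[Biq18]{Biq18} O. Biquard, Non dégénérescence et singularités des métriques d'Einstein asymptotiquement hyperboliques en dimension 4, \emph{Math. Ann.} 372 (2018).
\bibitem[Bri70]{Bri} E. Brieskorn, Die Monodromie der isolierten Singularitäten von Hyperflächen, \emph{Manuscripta Math.} 2 (1970).
\bibitem[dBS23]{dBS} M. de Borbon, C. Spotti, Some models for bubbling of (log) Kähler--Einstein metrics, arXiv:2309.03705.
\bibitem[Der83]{Der} A. Derdziński, Self-dual Kähler manifolds and Einstein manifolds of dimension four, \emph{Compositio Math.} 49 (1983).
\bibitem[Kro89]{Kro} P. B. Kronheimer, The construction of ALE spaces as hyper-Kähler quotients, \emph{J. Differential Geom.} 29 (1989).
\bibitem[LeB21]{LeB} C. LeBrun, Einstein manifolds, self-dual Weyl curvature, and conformally Kähler geometry, \emph{Math. Res. Lett.} 28 (2021).
\bibitem[LO26]{LO} C. LeBrun, T. Ozuch, Desingularizations of conformally Kähler, Einstein orbifolds, arXiv:2601.19215.
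\bibitem[Lee06]{Lee} J. M. Lee, Fredholm operators and Einstein metrics on conformally compact manifolds, \emph{Mem. Amer. Math. Soc.} 183 (2006).
\bibitem[LY86]{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, \emph{Acta Math.} 156 (1986).
\bibitem[MV20]{MV} P. Morteza, J. Viaclovsky, The Calabi metric and desingularization of Einstein orbifolds, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem[Ozu21]{Ozu21} T. Ozuch, Higher order obstructions to the desingularization of Einstein metrics, \emph{Camb. J. Math.} 9 (2021).
\bibitem[Ozu22]{Ozu22} T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds, II, \emph{Geom. Topol.} 26 (2022).
\bibitem[Ste77]{Ste} J. Steenbrink, Intersection form for quasi-homogeneous singularities, \emph{Compositio Math.} 34 (1977).
\bibitem[Taz25]{Taz} I. Tazoe, Bubbling limits of non collapsing polarized K3 surfaces, arXiv:2512.16320.
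\end{thebibliography}
\end{document}
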